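\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\E{{\mathbb{E}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\begin{frontmatter}

\title{Polygons that admit $k$ coronas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deciding which polygons tile the plane is an old problem. Mann, McLoud-Mann and Von Derau classified the convex pentagons that admit $i$-block transitive tilings for $i\le3$, and a computer search by Rao found that no other convex pentagon tiles. Both results start from a tiling of the whole plane. In this article we start from a bounded number of layers of tiles, called coronas. We prove that for each $n$ the $n$-gons that tile the plane, convex or not, fall into finitely many types, and that there is a number $H_n$ such that every $n$-gon admitting $H_n$ coronas tiles the plane. We also prove that a convex polygon with sufficiently many sides never admits two coronas. This bound is sharp, and it proves a conjecture of Mann for all large $n$. It follows that the finite Heesch numbers of convex tiles are bounded by an absolute constant. The proofs use no computer.
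\end{abstract}

\begin{keyword}
tiling \sep polygon \sep Heesch number
\end{keyword}

\end{frontmatter}

\section{Preliminaries}

Let $P$ be a closed topological disk in the Euclidean plane $\E^2$. A \emph{packing} by $P$ is a family of congruent copies of $P$, called \emph{tiles}, with disjoint interiors. Reflected copies are allowed. A packing that covers $\E^2$ is a \emph{tiling}, and if one exists then $P$ \emph{admits} a tiling.

An \emph{$n$-gon} is a disk bounded by a simple closed polygon with $n$ \emph{sides} and $n$ \emph{corners}. It need not be convex, but none of its angles equals $\pi$. Its side lengths are $a_1,\dots,a_n$ and its angles are $A_1,\dots,A_n$. For each tile $T$ we fix an isometry $h_T$ of $P$ onto $T$, so the sides and corners of $T$ have definite names even when $P$ is symmetric. A \emph{node} of $T$ is a point of its boundary that is a corner of some tile. At a node that is not one of its own corners, $T$ has a \emph{flat} angle. The nodes cut the sides into \emph{edges}.

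We say that $P$ \emph{admits $k$ coronas} if there are finite packings
\[\{P\}=\mathscr A_0\subset\mathscr A_1\subset\dots\subset\mathscr A_k\]
such that the union of each $\mathscr A_j$ lies in the interior of the union of $\mathscr A_{j+1}$. A tile that meets a tile of $\mathscr A_j$, $j<k$, then belongs to $\mathscr A_{j+1}$. The tiles of $\mathscr A_{k-1}$ are called \emph{surrounded}. The \emph{Heesch number} of $P$ is the supremum of these $k$. We allow holes, so our upper bounds also hold under the stricter definitions in use.

A \emph{type} of $n$-gon is a finite system of equations of the forms
\[\sum c_iA_i=c_0\pi\qquad\text{and}\qquad\sum d_ia_i=0\]
with integer coefficients. It is a \emph{tiling type} if every $n$-gon that satisfies it admits a tiling.

For vectors $p$ and $q$, we write $p\times q$ for their determinant. Two standard facts will be used repeatedly. The first is a form of the Jordan curve theorem, and the second combines theorems of Krylov--Bogolyubov and Poincar\'e.

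\begin{lemma}[The Crossing Lemma]
If two paths lie in a closed disk or half-plane, and their four endpoints alternate along its boundary, then the paths meet.
\end{lemma}

\begin{theorem}[Recurrence Theorem \cite{Wal}]
Let $\Theta$ be a continuous map of a compact metric space into itself, and let $p$ be a point. Some subsequence of the averages $\frac1N\sum_{j<N}\delta_{\Theta^jp}$ converges weakly to a $\Theta$-invariant probability measure $\mu$. If $E$ is a Borel set with $\mu(E)>0$, then some point of $E$ returns to $E$ infinitely often.
\end{theorem}

We call $\mu$ a \emph{limit measure} of $p$. A closed and open set that contains $\Theta^jp$ for only finitely many $j$ has measure $0$.

\subsection{Tilings and Coronas of Convex Polygons}

Every triangle and quadrilateral admits a tiling. The convex hexagons that do so form three types \cite{Rei}, and no convex polygon with seven or more sides does \cite{Niv}. Fourteen types of convex pentagon were found by Reinhardt, Kershner, James, Rice and Stein. Mann, McLoud-Mann and Von Derau \cite{MMV} studied \emph{$i$-block transitive} tilings, in which the pentagons group into patches of $i$ that are permuted transitively by symmetries. They showed that each $i$ allows only finitely many types, listed these for $i\le3$, and found a fifteenth type. Rao \cite{Rao} then showed, in a computer-assisted preprint, that every convex pentagon admitting a tiling is of one of the 15 types.

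A shape that admits no tiling has a finite Heesch number \cite{GS}, and Heesch's problem asks whether these numbers are bounded. In $\E^2$ the largest known value is 6 \cite{Bas1}. They are unbounded in $\E^3$ \cite{Bas2}, and for convex tiles of the hyperbolic plane \cite{Mai}. In $\E^2$ there are convex $n$-gons of Heesch number 1 for every $n\ge5$; see \cite{Aga,Kap,Sug}. Mann conjectured that no convex polygon with at least seven sides admits two coronas. D\v zuklevski \cite{Dzu} records this conjecture and reports, in December 2026, that there are no results toward it. We know of no earlier bound on the finite Heesch numbers even of convex pentagons.

In this article we strengthen the finiteness theorems of \cite{MMV} and \cite{Rao} in two ways. Convex pentagons are replaced by arbitrary $n$-gons, and a tiling of the plane is replaced by a number of coronas that depends only on $n$ (Theorem \ref{thm:types}). We then prove Mann's conjecture for all sufficiently large $n$ (Theorem \ref{thm:convex}). Together these settle Heesch's problem for convex tiles (Corollary \ref{cor:heesch}).

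Several ideas come from earlier work. Rao \cite{Rao} removes rare vertices by passing to a combinatorial limit, which he realizes as a tiling of a plane, half-plane or strip. Abstract gluings of polygons are used by Demaine and Langerman \cite{DL}, and the role of maximal segments in deforming a tiling goes back to Kenyon \cite{Ken}. Our crossing arguments are in the spirit of Moore's theorem on disjoint triods \cite{Moo}.

\section{Combinatorial Results Concerning Coronas}\label{sec:comb}

In this section and the next, $n$ is fixed and $P_1,P_2,\dots$ are $n$-gons of diameter 1 such that $P_k$ admits $k$ coronas. Let $\mathscr P_k$ be a packing that exhibits them. Our goal is a single tiling type satisfied by infinitely many $P_k$.

Regard $a_i$ and $A_i$ as sequences indexed by $k$. Let $R$ be the countable ring of sequences generated by the rational constants, $\pi$, and all $a_i$, $A_i$, $\cos A_i$, $\sin A_i$. By a diagonal argument, we pass to a subsequence along which each member of $R$ is eventually positive, eventually zero or eventually negative. Equations and inequalities in $R$ are meant for all large $k$, and it suffices to check them for infinitely many $k$.

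For $p,q\ge0$, write $p\lesssim q$ if $p\le Cq$ for some constant $C$, and $p\ll q$ if $Cp\le q$ for every constant $C$. Constants never depend on $k$. Either $p\lesssim q$ or $q\ll p$. If $p\lesssim q\lesssim p$, then $p$ and $q$ have the same \emph{order}.

\begin{lemma}\label{lem:orders}
The numbers $|\sin\theta|$, where $\theta$ is an integer combination of $\pi,A_1,\dots,A_n$, have only finitely many orders.
\end{lemma}

\begin{proof}
Subtracting a multiple of $\pi$, we may assume $|\theta|\le\pi/2$, so that $|\sin\theta|$ has the order of $|\theta|$. Positive numbers of different orders are linearly independent over $\mathbb Q$, and all the $\theta$ lie in a space of dimension at most $n+1$.
\end{proof}

Consider the integer linear equations among $\pi,A_1,\dots,A_n$, and those among $a_1,\dots,a_n$, that hold in $R$. Choose finitely many that span the rest, and call this type $\mathcal E$. Then $P_k$ is of type $\mathcal E$ for all large $k$. Moreover, any such equation satisfied by infinitely many $P_k$ is satisfied by every $n$-gon of type $\mathcal E$. We will show that $\mathcal E$ is a tiling type.

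\subsection{Diagrams}

A \emph{flag} consists of a tile, one of its sides, and one endpoint of that side, called the corner of the flag. Its \emph{label} is the name of the side together with the name of the corner. There are three \emph{moves} on the flags of surrounded tiles.
\begin{enumerate}
\item $\sigma_0$ changes the corner and keeps the tile and the side.
\item $\sigma_1$ changes the side and keeps the tile and the corner.
\item $\sigma_2$ depends on the tile lying across the side, next to the corner. If that tile also has a corner at this point, then $\sigma_2$ passes to its flag with the same corner and a side in the same direction. If it has a flat angle there, then $\sigma_2$ fixes the flag.
\end{enumerate}

A \emph{diagram} is a set of labeled flags, connected under three involutions $\sigma_0,\sigma_1,\sigma_2$, each finite subset of which can be \emph{realized} for infinitely many $k$. This means that the subset can be mapped injectively to flags of surrounded tiles of $\mathscr P_k$, preserving labels and moves. Whenever we argue geometrically about finitely many flags of a diagram, we do so in a realization with $k$ large.

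Diagrams with a distinguished \emph{root} flag form a compact metric space $\Omega$, in which two points are close if they agree on a large ball about the root. It is nonempty, since we may take a limit of balls about a flag of the central tile of $\mathscr P_k$.

An \emph{address} is a finite sequence of moves, together with the labels of all flags visited and a record of which moves fixed their flag. There are finitely many addresses of each length. An address determines the positions of the visited tiles relative to the first flag, and their corners have coordinates in $R$. In particular, each corner of a rooted diagram has a definite position relative to the root. The sides traversed by the moves $\sigma_0$ form a polygonal path, the \emph{trail} of the address. Tiles related by $\sigma_2$ share a segment ending at their common corner. Hence an arbitrarily small push moves the trail into the interior of the union of the visited tiles.

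The \emph{tiles}, \emph{sides} and \emph{vertices} of a diagram are the orbits of $\langle\sigma_0,\sigma_1\rangle$, $\langle\sigma_0\rangle$ and $\langle\sigma_1,\sigma_2\rangle$. A finite vertex is either a \emph{full} vertex, which is a cycle of corners with angle sum $2\pi$, or a \emph{half} vertex, which has angle sum $\pi$ and contains two flags fixed by $\sigma_2$. These angle equations follow from $\mathcal E$, so they all hold for one fixed $P_k$. Therefore \emph{there is a constant $D$ such that every finite vertex of every diagram has at most $D$ corners}. It follows that the set $\Omega_0$ of rooted diagrams whose vertices are all finite is closed.

\subsection{Adjacency Conditions for Banks}

Consider a diagram whose vertices are finite. Two sides are \emph{consecutive} if they contain the two fixed flags of a half vertex. A \emph{bank} is a maximal chain of consecutive sides. In a realization it runs along a straight line, with its tiles on one side of that line. A bank is finite, one-way infinite or two-way infinite.

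An \emph{end} of a bank is a flag of it that is not fixed by $\sigma_2$. This move takes it to an end of another bank, called a \emph{mate}. The two mates leave the same point along the same ray, on opposite sides of it. If one of them reaches the far end of the other, then it also ends there, because $\sigma_2$ does not fix the flag at that end. Thus two finite mates have equal lengths and are mates at both ends.

An infinite bank with a finite mate is called \emph{captive}. Each initial portion of a captive bank is shorter than the mate.

\begin{lemma}[The Gluing Lemma]\label{lem:glue}
If some diagram has only finite vertices and no captive bank, then $\mathcal E$ is a tiling type.
\end{lemma}

\begin{proof}
Let $Q$ be an $n$-gon of type $\mathcal E$. Take two copies of the diagram, and take a copy of $Q$ for each of their tiles. Lay the sides of each bank end to end, making the bank a segment, a ray or a line. Glue mates isometrically, matching their ends. This is possible because finite mates have equal lengths in $Q$, and the mate of a ray is a ray. Glue each line to its counterpart in the other copy of the diagram. Let $X$ be a component of the result.

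The corners of a full vertex are glued cyclically and fill a disk. Those of a half vertex fill a half-disk whose diameter lies on a bank. So at each point of a bank, other than a full vertex, two half-disks are glued together. Hence $X$ is a flat surface without boundary. Each tile has finitely many edges and each node lies on finitely many edges.

We next show that $X$ is complete. Call an edge \emph{short} if it is less than half as long as the shortest side of $Q$. At each end of an edge, at least one of the two adjacent tiles has a corner. Neither tile has corners at both ends of a short edge. So a short edge at a node $v$ borders a flat angle at $v$, and the tile with this flat angle has a corner at the other end of the edge. A node has at most one flat angle. Two short edges at $v$ would therefore make up a whole side, which is impossible.

Consequently, bounded subsets of the graph of edges meet only finitely many edges. Any two boundary points of $Q$ are joined along the boundary by a path of length at most a constant times their distance. So distances along the graph are at most a constant times distances in $X$. Bounded subsets of $X$ therefore meet finitely many tiles, and $X$ is complete.

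By the Killing--Hopf theorem, the universal cover of a complete connected flat surface is $\E^2$. The tiles of $X$ lift to a tiling of $\E^2$ by $Q$.
\end{proof}

\section{Possible Diagrams for a Sequence of $n$-gons}

Two things can prevent the gluing: infinitely many tiles at a point, and infinitely many tiles along a side. We remove both in the same way. We choose the tightest such family of tiles and move along it. Any second family nearby would be repeated with a very small shift, and the two repetitions would cross.

\subsection{Eliminating infinite vertices}

\begin{lemma}\label{lem:vertices}
Some diagram has only finite vertices.
\end{lemma}

\begin{proof}
Let $\Theta$ move the root by $\sigma_1$ and then by $\sigma_2$. A flag $\phi_0$ \emph{starts a fan} if the flags $\phi_j=\Theta^j\phi_0$ are distinct and none of the moves fixes its flag. Every infinite vertex contains a fan. The $\phi_j$ belong to successive corners about one point, the \emph{apex}. Two of them with the same label differ by the rotation about the apex through the sum of the intervening angles. The \emph{pitch} of a fan is the largest angle that occurs in it infinitely often. Every pitch is $\ll1$.

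We may assume that fans exist. Among all fans of all diagrams, choose one of least pitch $\beta$, and let $\mu$ be a limit measure of its first flag. Almost surely the root starts a fan all of whose angles are at most $\beta$. Let $x$ be the position of the root. We claim that \emph{almost surely every infinite vertex has position $x$}.

Suppose not. There are only countably many addresses. Hence there are an address $\omega$ ending at a position $y\ne x$, and a label $\lambda$ whose corner has angle $\beta'\ge\beta$, for which the following event has positive measure:
\begin{quote}
The root starts a fan with all angles at most $\beta$. The address $\omega$ leads from the root to the start of a fan with all angles at most $\beta'$, in which $\lambda$ occurs infinitely often.
\end{quote}
By the Recurrence Theorem, there is a diagram in which this holds both for the root $\phi_0$ and for some $\phi_m$ with $m>0$. We call the two fans reached by $\omega$ the first and the second. The rotation $\gamma$ about $x$ that takes $\phi_0$ to $\phi_m$ has angle in $(0,m\beta]$, and it takes the start of the first fan to the start of the second. Their apexes $y$ and $\gamma y$ are distinct, and $\gamma$ moves each point within distance 1 of $y$ by $O(\beta')$.

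Let $V$ be the path that starts at the flag $\lambda$ and follows the boundary of its tile. It reaches distance $1/2$ from its starting point. Consider the at most $2n$ distances from this point to the corners of the tile and to the lines of its sides. Choose $\rho\in[1/4,1/2)$ differing from all of them by at least a constant $c>0$, and let $C$ be the circle of radius $\rho$ about $y$. A copy of $V$ starting at $y$ first meets $C$ at a point that we call its \emph{exit}. It crosses $C$ there at an angle bounded away from $0$, and the corners before and after the exit are at distance at least $c$ from $C$. So moving this copy by a small amount $\eta$ moves its exit by $O(\eta)$.

Suppose that $\lambda$ occurs at angle $t$ from the start of one of the two fans. The exit of the corresponding copy of $V$ has polar angle $\kappa+t$ for the first fan, and $\kappa+t+O(\beta')$ for the second. Neither $\kappa$ nor the implied constant depends on $t$. In each fan every such $t$ is $\lesssim\beta'\ll1$, and these $t$ exceed any given multiple of $\beta'$. So we can choose $t_1<t_2<t_3<t_4$, alternately from the first and the second fan, whose exits lie on $C$ in this order.

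Push the four paths into the interiors of their tiles, keeping their starting points fixed. Paths 1 and 3 join at $y$, and paths 2 and 4 join at $\gamma y$. By the Crossing Lemma the two joined paths meet. Neither apex is interior to a tile, so a tile of the first fan overlaps a tile of the second and must equal it. But one has the corner of $\lambda$ at $y$ and the other has it at $\gamma y$. This proves the claim.

Fix a diagram in which every infinite vertex has position $x$. Suppose that, for some $r$, every flag is within $r$ moves of an infinite vertex. Then the squared distance from $x$ to a corner takes only finitely many values. Let $y$ be a corner at which it is greatest. Since $y\ne x$, the vertex of this corner is finite, so its tiles cover a half-disk centered at $y$. One of them contains a point farther from $x$ than $y$ is, and hence has such a corner. This is a contradiction.

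Thus for each $r$ some flag has no infinite vertex within $r$ moves. Root the diagram at these flags and take a limit point in $\Omega$. Each vertex of the limit has at most $D$ corners.
\end{proof}

\subsection{Eliminating captive banks}

\begin{lemma}\label{lem:banks}
Some diagram has only finite vertices and no captive bank.
\end{lemma}

\begin{proof}
We work in $\Omega_0$, which is compact and nonempty. Now let $\Theta$ apply $\sigma_0$ and then, if the flag reached is fixed by $\sigma_2$, pass to the other fixed flag of its vertex. This map is continuous because vertices have bounded size. A flag $\phi_0$ \emph{starts a row} if the passage is made at every step, so that the flags $\phi_j=\Theta^j\phi_0$ advance along an infinite bank. Let $u$ be the unit vector along the row. Two of the $\phi_j$ with the same label differ by a translation parallel to $u$.

The \emph{pitch} $a$ of a row is the largest side length that occurs in it infinitely often. Next consider the addresses that can be followed from infinitely many $\phi_j$, and the sides $e$, regarded as vectors, at which they end. The \emph{height} $h$ of the row is a value of $|u\times e|$ of largest order. It exists by Lemma \ref{lem:orders}, and it is positive because adjacent sides are not parallel. By the same lemma, the products $ah$ have only finitely many orders.

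We may assume that captive banks exist. Choose one for which $ah$ has least order, and let $\mu$ be a limit measure of its end. Almost surely the following holds:
\begin{quote}
$(*)$ The root starts a row with all sides at most $a$. If $u$ is its direction, then $|u\times e|\lesssim h$ for every side $e$ of the diagram.
\end{quote}
We will show that almost surely there is no captive bank.

Consider a captive bank with pitch $a'$ and height $h'$, so that $ah\lesssim a'h'$. It has a tail whose sides are all at most $a'$ and which lies along a single side $b$ of the mate. In particular $a'\ll|b|$. Record the pitch $a'$, addresses leading from the root to the start of the tail and to $b$, and an address $\upsilon$ that occurs infinitely often along the tail and gives the height $h'$. There are countably many possible records.

If captive banks occur with positive probability, then so does one particular record. By the Recurrence Theorem, there is a diagram satisfying $(*)$ in which this record is valid from the root $\phi_0$ and from $\phi_m$ for infinitely many $m$. The translation $z=z_m$ from $\phi_0$ to $\phi_m$ is a positive multiple of $u$. Its length increases with $m$ and is at most $ma$. So for each fixed $m$,
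\begin{equation}\label{eqn:sweep}
|z\times e|\lesssim ah\lesssim a'h'\quad\text{for every side }e.
\end{equation}
This translation carries the start of the first tail to the start of the second. It carries the tile $B$ with side $b$ to a tile $B+z$.

Let $u'$ be the direction of the two tails. If $u\times u'=0$, then $h'\lesssim h$, so $a\lesssim a'$ and $|z|\ll|b|$. The distinct tiles $B$ and $B+z$ would then overlap. Therefore $u\times u'\ne0$, and the numbers $u'\times z_m$ are all different.

Put the origin on $b$, and call $u'\times p$ the \emph{level} of a point $p$. Let the \emph{first family} consist of $B$ and all tiles visited when $\upsilon$ is followed from a flag of the first tail. Different starting flags give translates parallel to $u'$, so the corners of this family have only finitely many levels. The second family is defined in the same way, and its levels are shifted by $u'\times z$. Fix $m$ so that $u'\times z$ is not a difference of two levels of the first family. Then \emph{no tile belongs to both families}.

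Let $V$ be the trail of $\upsilon$, started on $b$ and followed by the side at which $\upsilon$ ends. The largest absolute level $H$ on $V$ is at least $h'/2$. Choose $\rho\in[H/2,H]$ differing by at least $cH$ from the absolute level of every corner of $V$, where $c>0$ is a constant. Then $V$ first leaves the strip of absolute levels less than $\rho$ along a side $e$ with $|u'\times e|\ge cH$. Applying (\ref{eqn:sweep}) to $b$ gives
\[|u'\times z|\lesssim a'h'/|b|\ll H.\]
So $V+z$ first leaves the strip along $e+z$, through the same boundary line. By (\ref{eqn:sweep}), the exit is shifted along that line by
\[|z\times e|/|u'\times e|\lesssim a'.\]

Thus a copy of $V$ starting at distance $t$ along a tail exits at abscissa $\kappa+t$ for the first tail, and $\kappa+t+O(a')$ for the second, uniformly in $t$. In each tail every such $t$ is $\lesssim a'$, and these $t$ exceed any given multiple of $a'$. Choose four copies, alternately from the two tails, whose exits alternate. Join the first and third along $b$, and the second and fourth along $b+z$. Push the two resulting paths into the interiors of the unions of their respective families. By the Crossing Lemma they meet, so the families share a tile. This is a contradiction.
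\end{proof}

\subsection{The number of types}

\begin{theorem}\label{thm:types}
For each $n\ge3$ there are an integer $H_n$ and a finite list of tiling types such that the following are equivalent for every $n$-gon $P$, convex or not.
\begin{enumerate}
\item $P$ admits $H_n$ coronas.
\item $P$ admits a tiling of the plane.
\item $P$ is of one of the listed types.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $3\Rightarrow2\Rightarrow1$ hold for any list and any $H_n$. There are countably many tiling types, say $\mathcal E_1,\mathcal E_2,\dots$. Suppose that for each $k$ some $n$-gon $P_k$ admits $k$ coronas but is of none of the types $\mathcal E_1,\dots,\mathcal E_k$. We may scale each $P_k$ to have diameter 1. By Lemmas \ref{lem:glue} and \ref{lem:banks}, infinitely many $P_k$ satisfy a single tiling type, which is a contradiction. So for some $k$ we may take $H_n=k$ and the list $\mathcal E_1,\dots,\mathcal E_k$.
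\end{proof}

For a polygon with real algebraic coordinates, each equation of a type can be tested exactly. For an angle equation, check whether the algebraic number $\exp(\sqrt{-1}\sum c_iA_i)$ is $\pm1$, and then estimate the sum. This yields the following result.

\begin{corollary}
For each fixed $n$, it is decidable whether an $n$-gon with real algebraic coordinates admits a tiling.
\end{corollary}

\section{Convex Polygons That Admit Two Coronas}

For convex tiles, the dependence on $n$ can be removed.

\begin{theorem}\label{thm:convex}
There is an integer $n_0$ such that no convex polygon with $n_0$ or more sides admits two coronas.
\end{theorem}

Throughout this section, $P$ is a convex polygon of diameter 1 and area $w$, with at least seven sides. We fix a packing with two coronas and central tile $T_0$, so every tile meeting $T_0$ is surrounded. All constants, including those implied by $O(\cdot)$, are absolute, and $\varepsilon$ is a sufficiently small constant. We must show that $P$ has $O(1)$ sides.

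We use two consequences of convexity. First, any two segments $p,q$ contained in a tile satisfy
\begin{equation}\label{eqn:chords}
|p\times q|\le2w.
\end{equation}
Second, shrinking a tile by the factor $1/5$ toward one of its points $x$ gives a subset of the tile. This subset has area $w/25$, lies within distance $1/5$ of $x$, and contains a segment of length $1/10$ starting at $x$.

\subsection{Adjacency conditions for sharp corners}

A corner is \emph{sharp} if its angle is at most $2\pi/3$. There are at most five sharp corners. At each one fix a \emph{spine}, which is a segment of length $1/3$ that starts at the corner and otherwise lies in the interior of $P$. Orient the boundary of $P$, and carry the spines and the orientation to each tile $T$ by $h_T$.

Write $\epsilon_x$ for the exterior angle at a corner $x$. For a closed boundary arc $I$, let $\ell(I)$ be its length and $\tau(I)$ the sum of the exterior angles at its corners. The arc is \emph{small} if both are at most $\varepsilon$. For points $x<x'$ of a small arc, put
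\[g(x,x')=\sum(\epsilon_y+w),\]
where the sum is over the corners $y$ strictly between them.

Let $x$ be a node on a small arc of a surrounded tile $T$. At least three tiles meet at $x$, and the angle of $T$ there exceeds $2\pi/3$. So one of the two tiles next to $T$ has a sharp corner at $x$. Choose such a tile and call it the \emph{child} of $T$ at $x$. It shares with $T$ a segment starting at $x$. Its \emph{kind} records the name of the sharp corner, which of its two sides contains the segment, and whether the segment runs forward or backward along the boundary of $T$. There are at most 20 kinds. The node and the kind determine the position of the child relative to $T$.

Given a small arc of $T$, let $\Delta$ be the disk of radius $1/4$ about its first point. The spine of each child on the arc crosses $\partial\Delta$ once, almost perpendicularly, at a point called its \emph{exit}.

Let $U,U'$ be children of the same kind at nodes $x<x'$ of the arc. A direct isometry takes $U$ to $U'$ and $x$ to $x'$. Its angle $\theta$ is at most $\tau([x,x'])$ and at least the sum of the exterior angles strictly between $x$ and $x'$. If $u$ is the unit vector along the spine of $U$, the \emph{spread} of the two children is
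\[F=\theta+|u\times(x'-x)|.\]

\begin{lemma}[The Channel Lemma]\label{lem:channel}
With this notation, the following hold.
\begin{enumerate}
\item The exits of children of the same kind lie on a short arc of $\partial\Delta$, in the order of their nodes. Those of $U$ and $U'$ are at least $F/10$ apart.
\item A segment of length $1/10$ that starts on the arc strictly between $x$ and $x'$, and lies in a tile other than $T,U,U'$, makes an angle $O(F)$ with $u$.
\item If at least two corners of $T$ lie strictly between $x$ and $x'$, then $g(x,x')=O(F)$.
\item If $[x,x']$ consists of $q$ edges, then $F=O(\theta+qw)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the boundary of $T$ runs counterclockwise. Let $v_0$ be its direction along the segment shared with $U$. The spine points outward, so $u\times v_0>0$. Each unit tangent $v$ of $[x,x']$ is within $\theta$ of $v_0$, so $u\times v\ge-\theta$. Hence, for $p\in[x,x']$,
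\[-\varepsilon\theta\le u\times(p-x)\le u\times(x'-x)+\varepsilon\theta.\]
The exit of $U'$ is at some distance $\rho\ge1/5$ from $x'$. Its signed distance from the line of the first spine is
\[u\times(x'-x)+\rho\sin\theta\ \ge\ |u\times(x'-x)|-2\varepsilon\theta+\theta/6\ \ge\ F/10.\]
This distance is also at most $F\le2\varepsilon$. Part 1 follows.

The two spines and the arc $[x,x']$ form a path that cuts $\Delta$ in two. Call the part on the outer side of $[x,x']$ the \emph{channel}. By the sign just computed, it is the part bounded by the short arc between the exits. It lies within $O(F)$ of the line of the first spine, so its area is $O(F)$, and it extends at most $\varepsilon$ behind $x$. Suppose that a tile $W\ne T,U,U'$ touches $T$ strictly between $x$ and $x'$. The interior of $W\cap\Delta$ is connected and misses the cutting path, so it lies in the channel. Part 2 follows.

Suppose that $N\ge2$ corners lie strictly between $x$ and $x'$. By convexity, the $N+1$ sides meeting the open arc share edges with $N+1$ different tiles. At least $N-1$ of these differ from $U$ and $U'$, and each of them has area at least $w/25$ in the channel. So $Nw=O(F)$, which with $\theta\le F$ gives Part 3.

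Finally, let $e$ be an edge of $[x,x']$. The tile across $e$ contains a segment of length $1/10$ at an angle $O(F)$ to $u$. This follows from Part 2, or from the spine if the tile is $U$ or $U'$. By (\ref{eqn:chords}), $|u\times e|\le20w+O(F|e|)$. Summing over the edges gives $F\le\theta+20qw+O(\varepsilon F)$, which is Part 4.
\end{proof}

The next lemma says that two nearly coincident tiles cannot have matching children at many well-separated corners. Put $m=101$.

\begin{lemma}[The Twin Lemma]\label{lem:twin}
There is a constant $M$ with the following property. Let $x_1<\dots<x_m$ be corners on a small arc of $P$, with at least two corners between any two of them. Let $T\ne T'$ be surrounded tiles with $h_{T'}=\gamma h_T$, where $\gamma$ is a direct isometry of angle $\theta\ge0$. Suppose that $\gamma$ displaces a sharp corner of $T$, with spine direction $u$, by the vector $z$, and that for every $j$,
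\[g(x_j,x_{j+1})\ge M(\theta+|u\times z|)\qquad\text{and}\qquad\ell([x_j,x_{j+1}])\ge M|z|.\]
Then at some $x_j$ the children of $T$ and $T'$ are of different kinds.
\end{lemma}

\begin{proof}
Suppose not. Six of these children of $T$ have the same kind, and $\gamma$ carries them to children of $T'$. At most one of the six is $T'$, and at most one is carried to $T$. Let $U_1,\dots,U_4$ be four of the others, in order.

Consider any two of the four. Let $F$ be their spread, $y$ the chord joining their nodes, and $v$ the direction of either spine. By the hypotheses and Lemma \ref{lem:channel}, Part 3,
\[\theta+|u\times z|=O(F/M),\qquad w=O(F),\qquad |z|\le2|y|/M.\]
We have $|y\times u|\le6w$ by (\ref{eqn:chords}), and $|y\times v|=O(F)$ by the definition of spread. Hence $|u\times v|=O(F/|y|)$, and
\[|z\times v|\le|z\times u|+|z|\,|u\times v|=O(F/M).\]
Each point of the spine is displaced by $z+O(\theta)$. This displacement has length $O(1/M)$, and its component perpendicular to $v$ is $O(F/M)$. So the image of the spine crosses $\partial\Delta$ within $O(F/M)$ of the original exit. If $M$ is large, Lemma \ref{lem:channel}, Part 1 shows that the spines of $U_1,\gamma U_2,U_3,\gamma U_4$ cross $\partial\Delta$ at distinct points, in this order.

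Join the first and third of these points by a path in $\Delta$ that lies in the interior of $U_1\cup T\cup U_3$. To do this, follow the spines and pass through the segments shared with $T$. Join the second and fourth in the same way through $\gamma U_2\cup T'\cup\gamma U_4$. By the Crossing Lemma, the two triples of tiles have a tile in common. But $T\ne T'$, and our choice excludes $U_i=T'$ and $\gamma U_j=T$. Also $U_i\ne\gamma U_j$, since their spines at the sharp corner of the same name are different. This is a contradiction.
\end{proof}

\subsection{Stretches of the central tile}

Put $K=20^{m+1}+1$. A \emph{stretch} is a small arc $I$ of $T_0$ that contains at least $K$ nodes. Its \emph{weight} is $\tau(I)+w$.

\begin{lemma}\label{lem:sparse}
Let $t>0$. Consider disjoint stretches on one small arc of $T_0$, no two of which lie in the same side, and whose weights lie in $[t,2t]$. There are only $O(1)$ of them.
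\end{lemma}

\begin{proof}
Let $L$ be a large constant, and suppose there are at least $m(2L+2)$ stretches. Form $m$ successive groups of $2L+2$ consecutive stretches. The arc spanned by any two stretches has a corner in its interior. Let $x_j$ be such a corner for the first two stretches of group $j$. Between $x_j$ and $x_{j+1}$ lie $2L$ whole stretches and at least $L$ corners. So if $I$ is the shortest stretch, then
\[g(x_j,x_{j+1})\ge Lt\qquad\text{and}\qquad\ell([x_j,x_{j+1}])\ge2L\,\ell(I).\]

The children of $T_0$ at $K$ consecutive nodes of $I$ are surrounded. By the choice of $K$, two of them have the same kind and also have children of the same kinds at all of $x_1,\dots,x_m$. For these two, $|z|\le\ell(I)$, and Lemma \ref{lem:channel}, Part 4 gives
\[\theta+|u\times z|=O(\tau(I)+Kw)=O(t).\]
If $L$ is large enough, this contradicts the Twin Lemma.
\end{proof}

The perimeter and the total exterior angle of $P$ are bounded. So all but $O(1)$ corners of $T_0$ lie on $O(1)$ disjoint small arcs, which we now fix. On each arc, group the corners into runs of $K$ consecutive ones, leaving fewer than $K$ over. Each run spans a stretch, which we call \emph{standard}. Call a side on these arcs \emph{crowded} if its interior contains $K$ nodes. Such a side contains a stretch of weight $w$. Lemma \ref{lem:sparse} has two consequences:
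\begin{itemize}
\item For each $t>0$, only $O(1)$ standard stretches have weights in $[t,2t]$.
\item Only $O(1)$ sides are crowded.
\end{itemize}

\begin{lemma}\label{lem:valence}
There is a constant $G$ such that, with $O(1)$ exceptions, at most $G$ sharp corners meet at each corner of $T_0$.
\end{lemma}

\begin{proof}
It suffices to treat one of the fixed small arcs, and we may assume that it has more than $2m$ standard stretches. Call the $2m$ of greatest weight \emph{heavy}, and let $t$ be the least of their weights. Choose a corner $x_j$ in the $(2j-1)$-th heavy stretch along the arc. A whole heavy stretch lies between $x_j$ and $x_{j+1}$, so $g(x_j,x_{j+1})\ge t$.

The other standard stretches have weights at most $t$. Summing over the ranges $[2^{-r-1}t,2^{-r}t]$ shows that their total weight is $O(t)$. Delete the heavy stretches, the leftover corners and the crowded sides. What remains consists of $O(1)$ arcs, which we call \emph{pieces}. On each piece the exterior angles sum to $O(t)$. The number $q$ of its edges satisfies $qw=O(t)$, because each side has at most $K$ edges and each standard stretch has $K$ corners and weight at least $w$. By Lemma \ref{lem:channel}, Part 4, any two children of the same kind on a piece have spread $O(t)$.

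On each piece, set aside the first and the last corner at which each kind of child occurs. Every other corner $x$ lies strictly between two children of the same kind. Apart from these two children, consider the tiles that have a sharp corner at $x$. They are surrounded, and by Lemma \ref{lem:channel}, Part 2 the directions of their spines at $x$ lie in an interval of length $O(t)$.

Sort these tiles by the name of the sharp corner, by handedness, and by the kinds of their children at $x_1,\dots,x_m$. There are $O(1)$ classes. If more than $G$ sharp corners meet at $x$, then two tiles of one class differ by a rotation about $x$ through an angle $O(t/G)$. For $G$ large enough, this contradicts the Twin Lemma with $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Call a corner of $T_0$ \emph{ordinary} if it lies on a standard stretch and at most $G$ sharp corners meet there. All but $O(1)$ corners are ordinary. Let $s_1>\dots>s_r$ be the positive numbers of the form $s$ or $s-\pi$, where $s$ is a sum of at most $G$ sharp angles. Then $r=O(1)$. Put $s_{r+1}=0$.

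At an ordinary corner $x$, at most one tile other than $T_0$ has an angle exceeding $2\pi/3$. The angles at $x$ sum to $2\pi$, so
\begin{equation}\label{eqn:corner}
\epsilon_x+\epsilon'\in\{s_1,\dots,s_r\},
\end{equation}
where $\epsilon'$ is either $0$ or an exterior angle of $P$.

Define the \emph{peak} of a standard stretch to be its largest exterior angle. A peak in $[t,2t]$ gives a weight in $[t+w,2K(t+w)]$. So for each $t>0$, only $O(1)$ standard stretches have peaks in $[t,2t]$. Let $N_j$ be the number with peak greater than $s_j$. By (\ref{eqn:corner}), $N_1=O(1)$.

Suppose that $N_j=O(1)$, where $j\le r$. Then only $O(1)$ peaks are at least $s_j/2$, and so only $O(1)$ exterior angles of $P$ are at least $s_j/2$. Let $x$ be ordinary with $\epsilon_x>s_{j+1}$. The sum in (\ref{eqn:corner}) is then at least $s_j$, so one of its two terms is at least $s_j/2$. This leaves $O(1)$ possible values for $\epsilon_x$. Each value is the peak of $O(1)$ standard stretches, and only $O(1)$ standard stretches contain a corner that is not ordinary. Hence $N_{j+1}=O(1)$.

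After $r=O(1)$ steps we obtain $N_{r+1}=O(1)$. But $N_{r+1}$ counts all standard stretches, so $P$ has $O(1)$ corners.
\end{proof}

\subsection{Summary of results for convex tiles}

Convex $n$-gons with Heesch number 1 exist for every large $n$ \cite{Kap}, so Theorem \ref{thm:convex} is sharp.

\begin{corollary}
For every sufficiently large $n$, the largest Heesch number of a convex $n$-gon is exactly $1$.
\end{corollary}

A convex disk that admits one corona is a polygon, since its boundary is covered by finitely many segments and points shared with its neighbors. Taking the largest of $2$ and the numbers $H_n$ with $n<n_0$ gives the next result.

\begin{corollary}\label{cor:heesch}
There is an absolute constant $H$ such that every convex disk admitting $H$ coronas admits a tiling of the plane.
\end{corollary}

The last corollary is the only statement in this article that relies on a computer search. It combines Theorem \ref{thm:types} with Rao's theorem \cite{Rao} and the list in \cite{MMV}.

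\begin{corollary}
A convex pentagon that admits $H_5$ coronas is of one of the 15 known types, and it admits an $i$-block transitive tiling with $i\le3$.
\end{corollary}

\section{Future Work: $7\le n<n_0$}

We have not proved Mann's conjecture in full. For $7\le n<n_0$ we obtain only a finite bound on the Heesch number, where the conjectured bound is 1. A value of $n_0$ could be extracted from the proof, but it would be enormous. The proof of Theorem \ref{thm:types} uses compactness and gives neither a value of $H_n$ nor the list of types. It would be particularly interesting to find the list for non-convex pentagons.

Heesch's problem for arbitrary plane tiles also remains open. Our results show that in any sequence of polygons with unbounded finite Heesch numbers, the number of sides is unbounded, and the polygons with large Heesch number are not convex.

\begin{thebibliography}{99}

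\bibitem{Aga} Y. Agaoka, An example of convex heptagon with Heesch number one, Mem. Fac. Integrated Arts Sci. Hiroshima Univ. Ser. IV 31 (2005), 117--123.

\bibitem{Bas1} B. Ba\v si\'c, A figure with Heesch number 6: pushing a two-decade-old boundary, Math. Intelligencer 43 (2021), 50--53.

\bibitem{Bas2} B. Ba\v si\'c, The Heesch number in $\E^3$ is unbounded, arXiv:2610.24281 (2026).

\bibitem{DL} E. D. Demaine and S. Langerman, Tiling with three polygons is undecidable, Proc. SoCG 2025, LIPIcs 332, article 39; arXiv:2409.11582.

\bibitem{Dzu} A. D\v zuklevski, Undecidability of tiling by convex prototiles, arXiv:2612.06357 (2026), Section 3.2.

\bibitem{GS} B. Gr\"unbaum and G. C. Shephard, Tilings and Patterns, W. H. Freeman, 1987.

\bibitem{Kap} C. S. Kaplan, Heesch numbers, part 3: bamboo shoots and ice cream cones, isohedral.ca (2017).

\bibitem{Ken} R. Kenyon, Rigidity of planar tilings, Invent. Math. 107 (1992), 637--651.

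\bibitem{Mai} A. Maiti, Unboundedness of the Heesch number for hyperbolic convex monotiles, arXiv:2603.27827 (2026).

\bibitem{MMV} C. Mann, J. McLoud-Mann and D. Von Derau, Convex pentagons that admit $i$-block transitive tilings, arXiv:1510.01186 (2015); Geom. Dedicata 194 (2018), 141--167.

\bibitem{Moo} R. L. Moore, Concerning triods in the plane and the junction points of plane continua, Proc. Nat. Acad. Sci. USA 14 (1928), 85--88.

\bibitem{Niv} I. Niven, Convex polygons that cannot tile the plane, Amer. Math. Monthly 85 (1978), 785--792.

\bibitem{Rao} M. Rao, Exhaustive search of convex pentagons which tile the plane, arXiv:1708.00274 (2017).

\bibitem{Rei} K. Reinhardt, \"Uber die Zerlegung der Ebene in Polygone, dissertation, Frankfurt, 1918.

\bibitem{Sug} T. Sugimoto, Convex pentagons with positive Heesch number, arXiv:1802.00119 (2018).

\bibitem{Wal} P. Walters, An Introduction to Ergodic Theory, Springer, 1982.

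\end{thebibliography}

\end{document}
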